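\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\fd}{\mathfrak{d}}
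\newcommand{\eps}{\varepsilon}
\newcommand{\red}{\partial_{\mathrm{red}}}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\begin{document}

\title[Regularity of planar free boundaries]{Regularity of planar free boundaries for weak and stationary solutions of the Alt-Caffarelli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local structure of every stationary solution of the Alt-Caffarelli problem in the plane. The free boundary is locally a finite union of analytic arcs, and near each of its points the solution has one of four explicit forms. In particular, components of the zero set cannot accumulate. No minimality, stability or non-degeneracy is assumed, and nothing is assumed about the topology of the positivity set. As a corollary, the free boundary of a weak solution consists of analytic curves with isolated tangencies. We also give an application to the Poisson kernel.
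\end{abstract}

\maketitle

\section{Introduction}

Regularity theorems for free boundaries usually start from a hypothesis that selects well-behaved solutions, such as minimality, stability, or some initial control on the geometry. It is natural to ask how much follows from the equation alone. For the obstacle problem in the plane, a complete answer was given by Sakai \cite{Sak91}, who classified the boundary points of an arbitrary open set with a Schwarz function. In this paper we answer the same question for the Alt-Caffarelli (or one-phase Bernoulli) problem
\begin{equation}\label{eq:AC}
\left\{\begin{aligned}
\Delta u&=0 &&\text{in }\Omega=\{u>0\},\\
|\nabla u|&=1 &&\text{on }\partial\Omega,
\end{aligned}\right.\qquad u\ge0 .
\end{equation}

Alt and Caffarelli \cite{AC81} introduced weak solutions of \eqref{eq:AC}. These grow linearly away from the free boundary and satisfy $\Delta u=\cH^{n-1}|_{\red\Omega}$. They showed that the free boundary of a weak solution is analytic outside a closed $\cH^{n-1}$-null set, and that this set can be non-empty in the plane: $\Omega$ may consist locally of two tangent discs. Recently, Domingo-Pasarin and Ros-Oton \cite{DR26} proved that there are no singular points when $\Omega$ is a Lipschitz domain. Their argument uses that $\{u=0\}$ has positive density, which excludes blow-ups of the form $\alpha|x\cdot e|$.

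Weak solutions belong to the larger class of stationary solutions, that is, critical points of $\int|\nabla u|^2+\chi_{\{u>0\}}$ under inner variations \cite{Wei98}. This class also contains limits of classical solutions, limits of singular perturbation problems \cite{Wei03,KW25}, and the extremal solutions of Perron's method \cite{AFS26}. Kriventsov and Weiss \cite{KW25} proved that the free boundary of a stationary solution is rectifiable and has locally finite measure. In the plane, finer descriptions are available under topological assumptions. Traizet \cite{Tra14} classified entire solutions of finite connectivity, and Jerison and Kamburov \cite{JK16} described classical solutions with simply connected positive phase. For the two-phase problem, finiteness of the branching set was proved in \cite{DSV,FSV26}.

Without such assumptions, the difficulty is that $\{u=0\}$ might have infinitely many components, or \emph{holes}. The periodic solutions of \cite{BSS76} show that $\alpha|x_2|$ is a limit of classical solutions with arbitrarily many holes, for every $0<\alpha\le1$. Hence the number of holes satisfies no a priori bound, and one might expect solutions whose holes shrink and accumulate at a point. Under Traizet's correspondence with minimal surfaces, this is the counterpart of the question of Gulliver and Lawson \cite{GL86} on isolated singularities of embedded minimal surfaces. We show that such an accumulation never happens.

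\subsection{Main results}

We identify $\R^2$ with $\CC$. For a convergent power series $\theta$ with real coefficients, we set
\[
Z_\theta(\zeta)=\int_0^\zeta e^{i\theta(s)}\,ds .
\]
Stationary solutions are defined precisely in Definition \ref{def:stat}.

\begin{theorem}\label{thm:main}
Let $u$ be a stationary solution in $B_1\subset\R^2$, and let $0\in\partial\Omega$. Then one of the following holds in a neighborhood of $0$.
\begin{enumerate}[label=(\alph*)]
\item \emph{Regular point.} $\Omega=Z_\theta(\{\Im\zeta>0\})$, and $u\circ Z_\theta=(\Im\zeta)_+$.
\item \emph{Double point.} $\Omega$ is the disjoint union of the two sets $Z_{\theta_\pm}(\{\pm\Im\zeta>0\})$, whose boundaries meet only at $0$, and $u\circ Z_{\theta_\pm}=|\Im\zeta|$ for $\pm\Im\zeta>0$.
\item \emph{Cusp.} The map $Z(\zeta)=\int_0^\zeta e^{i\theta(\sqrt s)}ds$ sends a disc slit along $[0,\infty)$ conformally onto the complement of a closed cusp. The function $u$ vanishes on the cusp, and $u\circ Z=|\Im\zeta|$.
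\item \emph{Nodal point.} $u=|\Im\varphi^{k/2}|$, where $k\ge2$ is an integer and $\varphi$ is conformal with $\varphi(0)=0$.
\end{enumerate}
In particular, $\partial\Omega$ is locally a finite union of analytically parametrized arcs, and only finitely many components of $\{u=0\}$ meet a given compact subset of $B_1$.
\end{theorem}

All four cases occur. Two tangent discs give (b), and $\theta(s)=s$ gives (c).

For weak solutions only the first two cases are possible. We do not need the non-degeneracy condition of \cite{AC81}.

\begin{theorem}\label{thm:weak}
Let $u\ge0$ be continuous in $B_1\subset\R^2$. Assume that $\Omega=\{u>0\}$ has locally finite perimeter, that
\[
\Delta u=\cH^1|_{\red\Omega}\quad\text{in }B_1,
\]
and that
\begin{equation}\label{eq:density}
\cH^1(\red\Omega\cap B_r(z))\le Cr\quad\text{locally uniformly in }B_1 .
\end{equation}
Then every free boundary point is a regular point or a double point. Thus $\partial\Omega\cap B_1$ is a locally finite union of analytic curves, which meet only in pairs, tangentially and at isolated points.
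\end{theorem}

Condition \eqref{eq:density} is equivalent to the local Lipschitz continuity of $u$, so it holds for all weak solutions in the sense of \cite{AC81,DR26}. It cannot be dropped, as the domains of Keldysh and Lavrentiev \cite{KL37} show; see also \cite{LV91,Zha26}. In dimensions $n\ge3$ there are singular cones \cite{AC81}, and we make no claim there.

\subsection{Poisson kernel}

Applying Theorem \ref{thm:weak} to the Green function gives the following result. It requires no flatness and no quantitative connectivity.

\begin{theorem}\label{thm:poisson}
Let $\Omega\subset\R^2$ be a bounded domain of finite perimeter that is regular for the Dirichlet problem, and let $\omega$ be its harmonic measure with some pole. Assume that in a disc $B$ the bound \eqref{eq:density} holds and $\omega=Q\,\cH^1|_{\red\Omega}$, where $\log Q$ is harmonic in $B$ (for instance, constant). Then $\partial\Omega\cap B$ is a locally finite union of analytic curves with isolated tangencies.
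\end{theorem}

\subsection{Strategy of the proof}

Stationarity says that the Hopf differential of $u$ is the sum of a holomorphic function and the Beurling transform of $\chi_{\{u=0\}}$. The holomorphic part gives a conformal chart in which $u$ is close to $|y|$. In this chart we prove three exact identities (Lemma \ref{lem:id}). They show that a thin row of holes carries a tension, which controls the area of the holes and satisfies a first order differential inequality along the row. As a result, the holes cannot shrink fast enough to converge to a point. This settles the points with blow-up $\alpha|y|$ and $\alpha<1$, including the degenerate case $\alpha=0$. The case $\alpha>1$ is simpler.

The main case is $\alpha=1$. There we subtract the best approximation by a doubled analytic curve. If the remainder vanishes to finite order, the same identities give a frequency formula for its blow-ups. On each side of the point, the gap between the two sheets is then either closed or open. On a closed side we use the tension again, now with its sharp constant. On an open side, a balance of forces rules out necks between the sheets. Finally, we exclude infinite order by showing that the even moments of the zero set are controlled by Taylor coefficients of a holomorphic function.

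Several ingredients are borrowed. The frequency formula at degenerate points is due to V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11} (see also \cite{KW25}), who also combined it with the compactness theorem of \cite{Del91,EM94}. Three-annulus arguments go back to Simon \cite{Sim85}, and the balancing of necks is familiar from Traizet's constructions of minimal surfaces \cite{Tra02}. The moment argument is a nonlinear version of the local Hopf lemma of Baouendi and Rothschild \cite{BR93}.

\subsection{Organization of the paper}

Section \ref{sec:basic} collects basic properties of stationary solutions, and Section \ref{sec:charts} introduces the charts. In Section \ref{sec:hom} we study blow-ups at singular points. Sections \ref{sec:closed}, \ref{sec:open} and \ref{sec:infinite} treat closed rays, open rays and points of infinite order. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorems \ref{thm:weak} and \ref{thm:poisson} in Section \ref{sec:appl}.

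\section{Stationary solutions and basic properties}\label{sec:basic}

We write $z=x+iy$ and
\[
E=\{u=0\},\qquad G=Gu=u_y+iu_x,\qquad \Phi=G^2,\qquad S(u)=|\nabla u|^2I-2\nabla u\otimes\nabla u .
\]
If $u=\Im H$ with $H$ holomorphic, then $Gu=H'$.

\begin{definition}\label{def:stat}
A function $u\ge0$ is a \emph{stationary solution} if it is locally Lipschitz, harmonic in $\Omega=\{u>0\}$, and
\[
\int S(u):DX+\int_\Omega\Div X=0
\]
for all compactly supported Lipschitz vector fields $X$.
\end{definition}

From now on we fix a stationary solution. Since the theorem is local, we may assume that it is $L$-Lipschitz. If we compose it with a conformal map $Z$ and multiply it by $c>0$, we obtain what we call a \emph{solution with weight} $q=c^2|Z'|^2$. Such a function is subharmonic and satisfies
\begin{equation}\label{eq:weight}
\int S(u):DX=\int_E\Div(qX),\qquad \Delta u^2=2|\nabla u|^2,\qquad |\nabla u|\le L\sqrt q .
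\end{equation}
When the weight is a constant $\Lambda$, we also have
\begin{equation}\label{eq:hopf}
\bar\partial\Phi=\Lambda\,\partial\chi_E,\qquad \sqrt\Lambda\,|\nabla\chi_E|\le2L\,\Delta u .
\end{equation}
The first relation is the first identity of \eqref{eq:weight} in complex notation. The second follows by mollifying $u$ in $\Div S(u)=-2\Delta u\,\nabla u$, as in \cite[Lemma 3.3]{KW25}.

We will use the following theorem of Delort and Evans--M\"uller \cite{Del91,EM94}:
\begin{equation}\label{eq:delort}
\text{if }\Delta u_j\ge0\text{ and }u_j\rightharpoonup u\text{ in }H^1_{\mathrm{loc}},\text{ then }(Gu_j)^2\to(Gu)^2\text{ in distributions.}
\end{equation}

\begin{remark}[Iteration]\label{rem:iter}
Let $C_0\ge2$ and $c>0$, let $M$ be large, and let $\mu_0$ be small depending on $C_0,c,M$. Suppose that non-negative numbers $\mu_k$ satisfy $\mu_{k+1}\le C_0^{k+1}\mu_k^{1+c}$ whenever $\mu_i\le M^{-i}\mu_0$ for all $i\le k$. By induction, $\mu_k\le M^{-k}\mu_0$ for all $k$. Thus, when proving such a recursion, we may assume that sums of the form $\sum_{i\le k}C^i\mu_i$ are $O(\mu_0)$.
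\end{remark}

The next proposition is known; see \cite{Wei98,Wei03,KW25,AFS26}.

\begin{proposition}\label{prop:known}
\begin{enumerate}[label=(\roman*)]
\item Suppose that solutions $u_j$ with weights tending to $1$ converge locally uniformly in $\CC$ to $y_+$, or to $(|y|-b)_+$ with $b>0$. Then, on compact sets and for large $j$, the zero set of $u_j$ is the region below one smooth graph, respectively between two smooth graphs. The graphs converge in $C^1$, and $Gu_j\to\pm1$ uniformly on the parts of $\{u_j>0\}$ above and below them.
\item At each free boundary point, either some blow-up is a rotation of $y_+$, or $E$ has density zero and all blow-ups are rotations of $\alpha|y|$, for a single $\alpha\ge0$.
\end{enumerate}
\end{proposition}

In the second case of (ii) we call the point \emph{singular}, and we call $\alpha$ its \emph{slope}.

\begin{proof}
If $|\Omega\cap B_2|$ is small, then $u=0$ in $B_1$. Indeed, \eqref{eq:hopf} and the relative isoperimetric inequality give
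\[
|\Omega\cap B_s|\le C\Delta u(B_s)^2\le C\delta^{-2}|\Omega\cap B_{s+\delta}|^2,
\]
and Remark \ref{rem:iter} applies.

The Weiss energy $r^{-2}\int_{B_r}(|\nabla u|^2+\chi_\Omega)-r^{-3}\int_{\partial B_r}u^2$ is non-decreasing, and blow-ups are $1$-homogeneous \cite{Wei98}. In the plane, they are therefore rotations of $ay_++a'y_-$. Passing to the limit in \eqref{eq:weight}, and using the previous paragraph, leaves the two cases of (ii). The limit of the energy is $\pi/2$ in the first case and $\pi$ in the second. In the second case $r^{-3}\int_{\partial B_r}u^2$ is non-decreasing, and its limit $\pi\alpha^2$ determines $\alpha$.

For (i), we may assume after a conformal change that the weights equal $1$. By \eqref{eq:weight}, $\chi_{\{u_j>0\}}\to0$ where the limit vanishes, so $u_j=0$ on compact subsets of the interior of that region. By monotonicity of the energy, $u_j$ has no singular points in a given compact set. Hence $u_j$ is a flat viscosity solution \cite[Lemma 8.3]{KW25}, and the $C^{1,\gamma}$ estimate of \cite{DeS11} applies.
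\end{proof}

The following lemma replaces Lipschitz bounds when the weight is large.

\begin{lemma}\label{lem:clear}
Let $u_j$ be solutions with constant weights $\Lambda_j$, and suppose that $u_j-c_j\to h$ in $L^1_{\mathrm{loc}}$, where $c_j\in\R$ and $h$ is harmonic with $\nabla h\neq0$. Then $u_j>0$ on any given compact set, for large $j$.
\end{lemma}

\begin{proof}
We may assume that $h_y\ge2$ near $\overline{B_2}$, and we drop the index $j$. Let $s_k=1+2^{-k}$ and $\mu_k=\Delta u(B_{s_k})$, so that $\mu_0\to0$. In $B_{s_k}$, write $u$ as a harmonic function $h_k$ plus the logarithmic potential of $\Delta u|_{B_{s_k}}$. By Remark \ref{rem:iter}, we may assume that $\partial_yh_k\ge1$ on the support of a cutoff $\phi$ between $B_{s_{k+1}}$ and $B_{(s_k+s_{k+1})/2}$. For $X=\phi e_2$, mollification and symmetrization give
\[
\Lambda\int_E\Div X=2\int X\cdot\nabla h_k\,d\Delta u+\frac1{2\pi}\iint_{B_{s_k}^2}\frac{(X(z)-X(z'))\cdot(z-z')}{|z-z'|^2}\,d\Delta u\,d\Delta u .
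\]
Since $|E\cap B_2|\to0$, the isoperimetric inequality and \eqref{eq:hopf} give $\Lambda|E\cap B_{s_k}|\le C\mu_k^2$. Hence $\mu_{k+1}\le C2^k\mu_k^2$. It follows that $u$ is harmonic in $B_1$, and thus positive there.
\end{proof}

By conformal invariance, the lemma also applies after a convergent sequence of conformal changes of variables.

\section{Conformal charts}\label{sec:charts}

Let $u$ have constant weight $\Lambda$, and let $H$ be conformal. To work \emph{in the chart $H$} means to replace $u$ by $u\circ Z$, where $Z=H^{-1}$. The new weight is $q=\Lambda|Z'|^2$. We keep the notation $u,z,E,\Phi$ in the chart, and we set
\[
w=u-|y|,\qquad \Psi=\Phi-1,\qquad A=yu_y-u=yw_y-w .
\]
Note that
\begin{equation}\label{eq:algebra}
|\nabla u|^2=1+\Re\Psi+2u_x^2,\qquad |\Psi|^2=(|\Phi|-1)^2+4u_x^2,
\end{equation}
and hence
\begin{equation}\label{eq:algebra2}
|\Psi|^2-(|\Phi|-1)\Re\Psi=2(1+|\nabla u|^2)\,u_x^2 .
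\end{equation}

\begin{lemma}\label{lem:id}
Let $\phi$ be a test function in the chart.
\begin{enumerate}[label=(\roman*)]
\item If $\phi_y=0$ near $\{y=0\}$ and $X=((y\phi)_y,-y\phi_x)$, then
\begin{equation}\label{eq:T}
\cQ(u,\phi)=\int_E\nabla q\cdot X,
\end{equation}
where
\[
\cQ(u,\phi)=\int\Bigl[-4u_x^2\phi_x+2u_xA\Bigl(\phi_{xx}-\phi_{yy}-\frac{2\phi_y}y\Bigr)+\frac{2\phi_{xy}}y\,(A^2-y^2u_x^2)\Bigr].
\]
\item We have
\begin{equation}\label{eq:V}
\int_\Omega\phi\,(|\Phi|-1)\Re\Psi=\int_E\bigl((q-1)y\phi\bigr)_y-\Re\int_\Omega(uG-y)\,\Psi\,(\phi_y-i\phi_x).
\end{equation}
\item In the original variables, let $\cF=f_1+if_2$ satisfy $d\cF=(\Phi-H'^2)\,dz+\Lambda\chi_E\,d\bar z$, and let $\tilde\phi=|H'|^{-2}\phi\circ H$. Then
\begin{equation}\label{eq:J}
\int_\Omega\phi|\Psi|^2-\int_E(q^2-1)\phi=\int\Bigl(\tfrac12\tilde\phi_{xx}f_2^2+\tilde\phi_{xy}f_1f_2+\tfrac12\tilde\phi_{yy}f_1^2\Bigr),
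\end{equation}
where the left-hand side is computed in the chart.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For any function $u\in H^1$, the expression $S(u):DX-2\nabla u\cdot\nabla(u\phi_x)$ equals
\[
-4u_x^2\phi_x+2u_xA\phi_{xx}+2\phi_{xy}(u_yA-yu_x^2)-2u_xu_y(2\phi_y+y\phi_{yy}).
\]
Substitute $u_y=A/y+u/y$ in the last two terms. The part coming from $u/y$ is the Jacobian of the pair $(y^2\phi_y,u^2/y^2)$, which integrates to zero. Therefore
\begin{equation}\label{eq:Q}
\cQ(u,\phi)=\int S(u):DX-2\int\nabla u\cdot\nabla(u\phi_x).
\end{equation}
Now use \eqref{eq:weight} and $\Div X=0$.

(ii) Testing \eqref{eq:weight} with $y\phi e_2$ gives
\[
\Re\int_\Omega\bigl[\phi\Psi+y\Psi(\phi_y-i\phi_x)\bigr]=-\int_E\bigl((q-1)y\phi\bigr)_y .
\]
By interior estimates, $u|\nabla G|$ is bounded. Hence $uG\Psi$ is Lipschitz, and $\bar\partial(uG\Psi)=\frac i2|\Phi|\Psi$ because $G$ is holomorphic in $\Omega$. Thus $\int[\phi|\Phi|\Psi+uG\Psi(\phi_y-i\phi_x)]=0$, and we subtract the two identities.

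(iii) The function $\cF$ exists by \eqref{eq:hopf}. Its Jacobian is $J=|\Phi-H'^2|^2-\Lambda^2\chi_E$, so the left-hand side of \eqref{eq:J} equals
\begin{equation}\label{eq:J1}
\int\tilde\phi J=\int f_2\,(\tilde\phi_x\,\partial_yf_1-\tilde\phi_y\,\partial_xf_1).
\end{equation}
Since $\bar\partial\cF$ is real, $\partial_yf_1=-\partial_xf_2$. Integrating by parts again gives \eqref{eq:J}.
\end{proof}

Let $\cC f=\frac1{\pi z}*f$ be the Cauchy transform, and let $\cS=\partial\cC$ be the Beurling transform. It has kernel $-1/(\pi z^2)$ and is an isometry of $L^2$ \cite{AIM09}. For $F\subset E$, we set
\[
\Phi_F=\Phi-\Lambda\cS\chi_F .
\]
By \eqref{eq:hopf}, $\Phi_F$ is holomorphic away from $E\setminus F$. Where it does not vanish, a primitive $H$ of $\sqrt{\Phi_F}$ is called the \emph{chart of $F$}. For this chart we can take $\cF=\Lambda\cC\chi_F$ in \eqref{eq:J}.

\begin{lemma}\label{lem:grad}
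Near a singular point of slope $\alpha>1$, the set $E$ has measure zero. Moreover, if $u$ is a solution with weight $q$ and $q^*\ge\sup_Eq$ is a constant, then $(|\nabla u|^2-q^*)_+$ is subharmonic.
\end{lemma}

\begin{proof}
Let $\alpha>1$. Rescale so that $|E\cap B_2|$ is small, and let $F_k=E\cap B_{1+2^{-k}}$. By Remark \ref{rem:iter}, we may assume that $|\Phi_{F_k}|$ is close to $\alpha^2$ on the support of a cutoff $\tilde\phi$ for the next ball. There, the Jacobian of $\cC\chi_{F_k}$ is non-negative on $\Omega$ and equals $|\Phi_{F_k}|^2-1\ge c>0$ on $E$. The proof of \eqref{eq:J} then gives
\[
|F_{k+1}|\le C4^k\int_{B_2}|\cC\chi_{F_k}|^2\le C4^k|F_k|^{3/2},
\]
so $|E\cap B_1|=0$. In particular, $\Phi$ is holomorphic near such a point.

For the second claim, it remains to show that $\limsup|\Phi|\le1$ at the other free boundary points, when the weight is $1$. At non-singular points this follows from Proposition \ref{prop:known}. At a point of slope $\alpha\le1$, let $d\cF=\Phi\,dz+\chi_E\,d\bar z$. After resc aling by a small radius, $\cF$ is uniformly close in $B_1$ to $\beta z$, where $|\beta|=\alpha^2$. Fix $\eta>0$. For every complex $c$ with $|c|\ge1+\eta$, the map $\cF-cz$ is quasiregular, because it is holomorphic in $\Omega$ and has differential $d\bar z-c\,dz$ a.e.\ in $E$. It has degree one in $B_1$ at every value taken in $B_{1/2}$. Hence it is injective in $B_{1/2}$, and so $\Phi\neq c$ in $\Omega\cap B_{1/2}$.
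\end{proof}

\begin{lemma}\label{lem:height}
Suppose that in the chart of $F$ the functions $|Z'|$, $|Z'|^{-1}$ and $|Z''|$ are bounded by $C_0$ on an open set $D\subset B_{C_0}$. Let $D'\subset D$ be connected, with $\dist(D',\partial D)\ge\delta$ and $\delta\le1/2$. Set $m=\Lambda|F|+\int_Du_x^2$. There is $p=p(C_0,L)$ such that, if $m\le\delta^p$, then after a vertical translation of the chart
\[
\sup_{D'}|w|\le\delta^{-p}\sqrt m,\qquad \int_{D'}|w|\le\delta^{-p}m .
\]
\end{lemma}

\begin{proof}
Cover $D'$ by balls of radius $c\delta$. On two overlapping balls, the $L^1$ estimate determines the same translation up to an admissible error. It is therefore enough to treat $D'=B_1$ and $D=B_R$, with $R$ large and $m$ small. Since $\Psi=\Lambda Z'^2(\cS\chi_F)\circ Z$, we have $\Psi=O(m)$ in distributions, and $|\Psi|\le Cm/d^2$ at distance $d\le1$ from $E$. If $u>0$ in $B_2$, then $G=\pm1+O(m)$ in $B_1$, and we are done. So assume that $u$ has a zero in $B_2$.

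\step1 Let $z_0$ be a zero of $u$, and let $d/\sqrt m$ be large. We claim that $u(z_0+d\,\cdot)/d$ is close to $|y|$ in $L^1_{\mathrm{loc}}$.

Along a sequence $u_j$ of such rescalings, $\partial_xu_j\to0$ in $L^2$ and $\Psi_j\to0$ in distributions. By \eqref{eq:algebra}, $|\nabla u_j|^2\to1$ as measures. Let $c_j$ be the mean of $u_j$ in $B_1$, and let $u_j-c_j\rightharpoonup u_\infty$. By \eqref{eq:delort}, $\nabla u_\infty=\pm e_2$ a.e., so the convergence is strong in $H^1_{\mathrm{loc}}$. Thus $u_\infty$ is a convex function of $y$ with slopes $\pm1$. It has a corner at $y=0$ by Lemma \ref{lem:clear}. Finally, $u_j\Delta u_j=0$ implies $c_j\to-u_\infty(0)$, and the claim follows.

\step2 By Step 1 and Lemma \ref{lem:clear}, a wide vertical double cone with vertex $z_0$ contains no zeros outside $B_{C\sqrt m}(z_0)$. On its axis, $G=\pm1+O(m/d^2)$ at distance $d$ from $z_0$. Integrating, we get $u(x_0,5)=5-y_0+O(\sqrt m)$. Since $u(\cdot,5)$ is constant up to $O(m)$, we can translate so that all zeros in $B_4$ lie in $\{|y|\le C\sqrt m\}$.

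For $|y|\ge2C\sqrt m$, the form of the kernel of $\cS$ gives $|\Psi|\le Cm/y^2$ and $\int|\Psi|\,dx\le Cm/|y|$. Hence, on the two sides of the strip,
\[
w=c_\pm+w_\pm,\qquad |w_\pm|\le Cm/|y|,\qquad \|w_\pm\|_{L^1}\le Cm,\qquad |c_\pm|\le C\sqrt m .
\]
Inside the strip, $u\le C\sqrt m$ by subharmonicity. Translate again so that $c_+=0$. Then $u^2-y^2=2c_-y_-+O(m)$. On the other hand, $\Delta(u^2-y^2)=2\Re\Psi+4u_x^2$ is $O(m)$ in distributions. Thus $c_-=O(m)$.
\end{proof}

The uniform estimate improves when the gradient is almost bounded by $1$.

\begin{lemma}\label{lem:sup}
Suppose that $|\nabla u|\le1+\eta\le2$ in a ball $B$ of radius $4$. Then
\[
|w|\le C(\|w\|_{L^1(B)}+\eta)
\]
in the concentric ball of radius $1$.
\end{lemma}

\begin{proof}
Since $w$ is Lipschitz, we may assume that $\beta=C_1(\|w\|_{L^1}+\eta)$ is small, where $C_1$ is a large constant. Then $w$ is harmonic for $|y|>1/8$, and $|w|\le\beta$ for $|y|\ge1/4$. Integrating $|u_y|\le1+\eta$ towards the axis gives $u\ge|y|-2\beta$. Hence $f=u-y+2\beta$ is non-negative and harmonic in $\Omega$, and $\Omega\supset\{y>2\beta\}$.

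By symmetry, it is enough to bound $f(z)$ when $0\le y\le1/4$. Let $d=\dist(z,E)$. If $d\le16\beta$, we use the Lipschitz bound. If $d\ge1/4$, we compare with $f(z+i/4)$ by Harnack's inequality. Otherwise, let $z_0$ be a nearest zero. Then $f(z_0+id)\le5\beta$, and $z_0+id$ is joined to $z$ in $\Omega$ by a Harnack chain of bounded length.
\end{proof}

\section{Homogeneity of blow-up limits}\label{sec:hom}

\subsection{A frequency formula}

For a function $g\in H^1_{\mathrm{loc}}$, written in the variables $z=e^{s+i\vartheta}$, we set
\[
\sH(s)=\int_0^{2\pi}g^2\,d\vartheta,\qquad \sI=\tfrac12\sH',\qquad \sG=\int_0^{2\pi}g_s^2\,d\vartheta .
\]

\begin{lemma}\label{lem:freq}
Let $\sH>0$, let $\ell\ge0$ be non-decreasing, and let $\beta>0$. Assume that
\[
\tfrac12\Delta g^2\ge|\nabla g|^2,\qquad \int_0^{2\pi}(g_\vartheta^2-g_s^2)\,d\vartheta=\ell'-\beta\ell,\qquad \lim_{s\to-\infty}e^{-\beta s}(\sH+\ell)=0 .
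\]
Then $\sN=(\sI-\ell)/\sH$ satisfies $\sN\ge\beta/2$ and
\begin{equation}\label{eq:freq}
\sN'\ge2\,\frac{\sG\sH-\sI^2}{\sH^2}+2\,\frac{\ell^2}{\sH^2}\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The hypotheses give $(\sI-\ell)'\ge2\sG-\beta\ell$. Hence
\[
\bigl(e^{-\beta s}(\sI-\ell-\tfrac\beta2\sH)\bigr)'\ge2e^{-\beta s}\int_0^{2\pi}(g_s-\tfrac\beta2g)^2\,d\vartheta\ge0 .
\]
The function being differentiated equals $\frac12(e^{-\beta s}\sH)'-e^{-\beta s}\ell$, so its limit at $-\infty$ is zero. Thus $2\sI-\beta\sH\ge2\ell$. It remains to insert this in
\[
\sN'\ge2\,\frac{\sG\sH-\sI^2}{\sH^2}+\frac{\ell\,(2\sI-\beta\sH)}{\sH^2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:degenerate}
Let $0$ have slope zero, and set $\sh(r)^2=\int_0^{2\pi}u(re^{i\vartheta})^2d\vartheta$. There is $N\ge1$ with $2N\in\mathbb Z$ such that, as $r\to0$,
\[
\sh(ar)/\sh(r)\to a^N,\qquad |E\cap B_r|=o(\sh(r)^2).
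\]
Up to subsequences and rotations, $u(r\,\cdot)/\sh(r)$ converges in $H^1_{\mathrm{loc}}$ to $\pi^{-1/2}|\Im z^N|$.
\end{proposition}

\begin{proof}
Testing \eqref{eq:weight} with radial fields shows that Lemma \ref{lem:freq} applies to $u$, with $\ell=|E\cap B_{e^s}|$ and $\beta=2$. Let $N=\sN(-\infty)$. Both terms in \eqref{eq:freq} are integrable at $-\infty$. This gives the two limits, and it shows that the rescalings converge weakly to a nonzero $N$-homogeneous function $u_\infty$. By \eqref{eq:hopf} and \eqref{eq:delort}, $(Gu_\infty)^2$ is entire, so it is a multiple of $z^{2N-2}$. Since $Nu_\infty=\Im(zGu_\infty)$, the limit has the stated form. It satisfies $\Delta u_\infty^2=2|\nabla u_\infty|^2$, so the convergence is strong.
\end{proof}

\subsection{Points of slope one}

Let $0$ have slope one, and assume that
\begin{equation}\label{eq:positive}
|E\cap B_r|>0\quad\text{for all }r>0 .
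\end{equation}
For an integer $d\ge2$, define
\[
e_d(r)=\inf_\theta\ \sup_{B_r}\bigl|u\circ Z_\theta-|y|\bigr| ,
\]
where $\theta$ ranges over the real polynomials of degree less than $d$ with $|\theta-\theta(0)|\le1$ in $B_r$. The function $e_d$ is positive, non-decreasing and $o(r)$.

Let $\theta_r$ attain the infimum up to a factor $2$. Every limit of $\theta_r(r\,\cdot)$ as $r\to0$ is constant, because it produces a map $Z$ with $|Z\cdot e|=|y|$ for some unit vector $e$. To first order, a variation $\dot\theta$ of $\theta=0$ changes $\Im Z_\theta^{-1}$ by $-\Re\int_0^z\dot\theta$. These functions are exactly the harmonic polynomials of degree at most $d$ that are even in $y$ and vanish at $0$. Hence, with a consistent choice of orientation,
\begin{equation}\label{eq:theta}
\sup_{B_r}|\theta_r-\theta_{r'}|\le Ce_d(2r)/r\qquad\text{for }r\le r'\le2r .
\end{equation}

\begin{lemma}\label{lem:lin}
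Let $\frac12<\gamma_1\le\gamma_2\le d$ and $r_j\to0$. Assume that, for every $s>0$,
\[
\limsup_j\,e_d(sr_j)/e_d(r_j)\le C\max(s^{\gamma_1},s^{\gamma_2}).
\]
Set $\eps=\eps_j=e_d(r_j)/r_j$. Along a subsequence, and after changing $\theta_{r_j}(r_j\,\cdot)$ by $O(\eps)$, the solutions $u_j=r_j^{-1}u\circ Z_{\theta_{r_j}}(r_j\,\cdot)$ have the following properties on compact sets.
\begin{enumerate}[label=(\roman*)]
\item $|w|\le C\eps$, $|\nabla u_j|\le1+C\eps$, and $w/\eps\to-g$ off the axis $\{y=0\}$.
\item The function $g\in H^1_{\mathrm{loc}}$ is even in $y$, harmonic off the axis, and not identically zero. It satisfies $|g|\le C\max(|z|^{\gamma_1},|z|^{\gamma_2})$.
\item As measures, $\chi_E/\eps\to2g\,\cH^1|_{\{y=0\}}$ and $\chi_\Omega|\Psi|^2/\eps^2\to2\Delta g^2$.
\item There is a measure $\lambda\ge0$ on the axis such that $\int S(g):DX=2\int\partial_xX_1\,d\lambda$ for all fields $X$ tangent to the axis. Lemma \ref{lem:freq} applies to $g$, with $\ell=2\lambda(B_{e^s})$ and $\beta=1$.
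\end{enumerate}
\end{lemma}

\begin{proof}
\step1 By \eqref{eq:theta}, $|w|\le C\eps$ on compact sets. Along a subsequence, $\sgn(y)w/\eps$ converges off the axis to a harmonic function $v$ of growth at most $|z|^d$. The weight equals $1$ on the axis and tends smoothly to $1$. Hence $q-1$ and $q_x$ are $o(\eps)$ on $E$, and $q_y=o(1)$. Since $|E|=O(\eps)$, all integrals over $E$ in Lemma \ref{lem:id} are $o(\eps^2)$.

Interior estimates give $|\Psi|\le C\min(1,\eps/|y|)$. So we may normalize $\cF$ to satisfy $|\cF|\le C\eps(1+|\log|y||)$. By \eqref{eq:J}, $\chi_\Omega\Psi/\eps$ is bounded in $L^2$. Its pointwise limit is $2Gv$, so $v$ belongs to $H^1$ on each side of the axis. Lemma \ref{lem:grad} now gives $|\nabla u_j|\le1+C\eps$.

Let $\chi_E/\eps\to b=b(x)\,\cH^1|_{\{y=0\}}$. Dividing $\Delta(u_j^2-y^2)=2\Re\Psi+4(\partial_xu_j)^2$ by $\eps$ and passing to the limit, we see that $v$ has jump $-b$ across the axis. The $L^2$ limit $\cF_\infty$ of $\cF/\eps$ has derivative $2Gv$ off the axis, and $\bar\partial\cF_\infty=b$. Thus $\Re\cF_\infty$ has no jump, $\Im\cF_\infty$ has jump $-2b$, and we may take $\Im\cF_\infty=2v$. Locally, $\cF_\infty$ is the sum of a holomorphic function and $\cC b$, and $\Im\cC b$ is odd in $y$. Consequently,
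\[
v=\psi-\sgn(y)\,g,
\]
where $\psi$ and $g$ are even, $\psi$ is a harmonic polynomial of degree at most $d$, and $2g=b$ on the axis.

Replacing $\theta_{r_j}$ by $\theta_{sr_j}$ changes neither $g$ nor $\psi(0)$. This gives the growth bound in (ii), and also $\psi(0)=0$. We can therefore modify $\theta_{r_j}$ so that $\psi=0$. If $g$ were zero, then $w/\eps$ and $\chi_\Omega\Psi/\eps$ would tend to zero in $L^1$. Lemmas \ref{lem:grad} and \ref{lem:sup} would give $\sup_{B_1}|w|=o(\eps)$, contrary to the definition of $\eps$.

\step2 Let $\fd=\frac12\Delta g^2-|\nabla g|^2$, which is supported on the axis. Passing to the limit in \eqref{eq:J}, and writing the result in the form \eqref{eq:J1}, we obtain
\[
\eps^{-2}\int_\Omega\phi|\Psi|^2\to-4\int g\nabla g\cdot\nabla\phi .
\]
This proves (iii). It also shows that $\fd$ is a non-negative measure, and that $4\fd$ is the part of the limit carried by the axis.

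Next, $(u_jG-y)/\eps$ is bounded and converges to $v+yGv$. So \eqref{eq:V} gives
\[
\lim\eps^{-2}\int_\Omega\phi\,(|\Phi|-1)\Re\Psi=-2\int g\nabla g\cdot\nabla\phi+O\Bigl(\int|y||\nabla g|^2|\nabla\phi|\Bigr).
\]
Concentrating $\phi$ near the axis, we find that the part of this limit carried by the axis is $2\fd$. Let $\tau$ be the corresponding part of $\lim(\partial_xu_j)^2/\eps^2$. By \eqref{eq:algebra2} and (i), we have $\tau\le\fd\le2\tau$. Therefore $\lambda=2\tau-\fd$ satisfies
\[
0\le\lambda\le\fd .
\]

\step3 In the limit, \eqref{eq:T} becomes $\cQ(g,\phi)=4\int\phi_x\,d\tau$. By \eqref{eq:Q}, this is the identity in (iv) for the fields of Lemma \ref{lem:id}(i). It extends to all tangent fields, because $S(g)$ is integrable and divergence free off the axis. Radial fields give $\int(g_\vartheta^2-g_s^2)\,d\vartheta=\ell'-\ell$. Finally, $\lambda(B_r)\le\fd(B_r)\le C\sup_{B_{2r}}g^2=o(r)$.
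\end{proof}

Let $N_d=\sup\{\gamma:e_d(r)=O(r^\gamma)\}\ge1$. We say that $0$ has \emph{infinite order} if $N_d\ge d$ for every $d$. Otherwise we say that it has \emph{finite order}, and we fix $d$ with $N=N_d<d$.

\begin{proposition}\label{prop:finite}
Let $0$ have finite order. Then, for each $\eta>0$ and all small $r$ and $sr$,
\begin{equation}\label{eq:doubling}
e_d(sr)\le C_\eta\max(s^{N-\eta},s^{N+\eta})\,e_d(r).
\end{equation}
Every limit $g$ in Lemma \ref{lem:lin} is $N$-homogeneous. Each half of the axis is either \emph{closed}, meaning that $g=0$ and $g_y\ne0$ on it, or \emph{open}, meaning that $g>0$ and $g_y=0$ on it. If $N=1$, both halves are closed. If $N>1$, then $N\ge3/2$, the type of each half does not depend on the sequence, and after a rotation
\begin{equation}\label{eq:smalltheta}
\sup_{B_r}|\theta_r|\le Cr^{1/4}.
\end{equation}
\end{proposition}

\begin{proof}
In Lemma \ref{lem:lin} we have $\sH'/2\sH=\sN+\ell/\sH$, and $\ell/\sH$ is square integrable at $-\infty$. Hence $\gamma_1\le\sN\le\gamma_2$. If $\sN$ is constant, then \eqref{eq:freq} shows that $g$ is homogeneous and $\lambda=0$. In that case (iv) gives $g_xg_y=0$ on the axis. Each half is then closed or open, and $2\sN\in\mathbb Z$.

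Let $\gamma\in(\frac12,d)$ with $2\gamma\notin\mathbb Z$, and set $f(r)=r^{-\gamma}e_d(r)$. We have just seen that Lemma \ref{lem:lin} cannot apply with $\gamma_1=\gamma_2=\gamma$. So there is $K$ such that
\[
f(r)\le\tfrac14\sup_{[r/K,Kr]}f\qquad\text{for all small }r .
\]
If $\gamma<N$, then $f$ is bounded, and it follows that $\sup_{(0,r]}f=\sup_{[r/K,r]}f\le K^\gamma f(r)$. If $\gamma>N$, then $f$ is unbounded. Applying the inequality at a point where $f$ is almost maximal on $[r,r_0]$, we get $\sup_{[r,r_0]}f\le\sup_{[r/K,r]}f\le K^\gamma f(r)$. This proves \eqref{eq:doubling}. Hence Lemma \ref{lem:lin} applies to every sequence $r_j\to0$, and $\sN\equiv N$.

If $N>1$, then $e_d(r)=O(r^{5/4})$, and \eqref{eq:smalltheta} follows by summing \eqref{eq:theta}. If both types occurred for the same half, they would occur along two sequences of radii with bounded ratio. But the limits along two such sequences are positive multiples of each other.
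\end{proof}

\section{Closed rays}\label{sec:closed}

In this section we treat three situations at once. In each of them we fix a cone $\Gamma$, an exponent $N$, and two functions $\sh$ and $\se$.
\begin{enumerate}[label=(\Roman*)]
\item The slope at $0$ is $\alpha=0$. Here $\Gamma=\CC$, $N$ and $\sh$ are as in Proposition \ref{prop:degenerate}, and $\se=\sh$.
\item $0<\alpha<1$. Here $\Gamma=\CC$, $N=1$ and $\se(r)=\sh(r)=r$.
\item $\alpha=1$ and $0$ has finite order $N$. Here $\sh(r)=r$ and $\se=e_d$. If $N=1$, we take $\Gamma=\CC$. If $N>1$, we assume that the positive half-axis is closed, and we take $\Gamma=\{|y|<x\}$.
\end{enumerate}
In all cases, $\sh(ar)\le C\sh(r)$ and $\se(ar)\le Ca^{N-1/4}\se(r)$ for $a\le1$.

\begin{proposition}\label{prop:closed}
In each of these situations, $|E\cap\Gamma\cap B_r|=0$ for small $r$.
\end{proposition}

\begin{proof}
Let $F(r)=E\cap\Gamma\cap B_r$. For a set $F\subset E$, define
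\[
\cT_F=\tfrac12\bigl(|\Phi|-\Re(\Phi\,\overline{\Phi_F})/|\Phi_F|\bigr).
\]
The measure $\cT_F\,dx\,dy$ becomes $u_x^2\,dx\,dy$ in the chart of $F$. Moreover,
\begin{equation}\label{eq:change}
\cT_{F'}\le2\cT_F+C|\Phi|\,|\Phi_{F'}/\Phi_F-1|^2 .
\end{equation}
Consider
\[
\mathsf m(r)=\frac{|F(r)|}{\se(r)\sh(r)}+\frac1{\se(r)^2}\int_{\Gamma\cap B_r\setminus B_{r/2}}\cT_{F(2r)} .
\]
We have $\mathsf m(r)\to0$. In (I) and (II), this follows from the strong convergence of the blow-ups. In (III), it follows from Lemma \ref{lem:lin}(iii). Indeed, on a closed ray $g=0$ and $\fd=0$, and $v$ is harmonic across the ray. So $(\Phi_F-1)/\eps$ and $\chi_\Omega\Psi/\eps$ have the same strong $L^2$ limit $2Gv$.

Suppose that the proposition fails. Then $\mathsf m>0$, and we can choose $r_j\to0$ such that
\begin{equation}\label{eq:peak}
\mathsf m(s)\le2\mathsf m_j\quad\text{for }s\le r_j,\qquad\text{where }\mathsf m_j=\mathsf m(r_j).
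\end{equation}
We replace $u$ by $u(r_j\,\cdot)/\sh(r_j)$, which has weight $\Lambda=r_j^2/\sh(r_j)^2\ge1$. We set $\eps=\se(r_j)/\sh(r_j)$ and pass to a subsequence along which the blow-ups converge.

Fix a small $a>0$. Constants $C_a$ may depend on $a$, and constants $C$ may not. Let $s_k=2+2^{-k}$, $F_k=F(s_k)$, and
\[
D_k=\Gamma\cap\{a/8<|z|<s_k-2^{-k-3}\},\qquad \mu_k=\frac{\Lambda|F_k|}\eps+\frac1{\eps^2}\int_{D_k}\cT_{F_k}.
\]
As above, $\mu_0\to0$ as $j\to\infty$. Under the inductive hypothesis of Remark \ref{rem:iter}, we will prove that
\begin{equation}\label{eq:claim}
\mu_{k+1}\le C\sqrt a\,\mathsf m_j+C_a^{k+1}\mu_k^{7/6}
\end{equation}
for $j$ large, uniformly in $k$. By \eqref{eq:change}, $\mathsf m_j\le3\mu_{k+1}$. So for small $a$ the first term in \eqref{eq:claim} can be absorbed. It follows that $\mu_k\to0$ as $k\to\infty$, and hence $\mathsf m_j=0$, which is a contradiction.

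Below, $\mu=\mu_k$, and $\lesssim$ denotes inequality up to a factor $C_a^{k+1}$. We write $\cR$ for any quantity with $|\cR|\lesssim\eps^2\mu^{7/6}$. All estimates are made on slightly smaller subsets of $D_k$.

\step1 The zero set of the blow-up consists of finitely many rays. In a sector around each of those contained in $\Gamma$, we use the chart of $F_k$. By Remark \ref{rem:iter}, $\Phi_{F_k}-\Phi_{F_0}=o(\eps)$ in $C^3(D_k)$. Up to rotations and constant factors, the charts therefore converge to $z^N$ in (I), and to $z$ in (II) and (III).

We normalize them by Lemma \ref{lem:height}, which applies with $m\le\eps\mu$. Thus $\|w\|_{L^1}\lesssim\eps\mu$, and $\beta=\sup|w|$ satisfies $\beta^2\lesssim\eps\mu$. We also have
\[
\beta\lesssim\eps\mu^{1/3}.
\]
This is immediate when $\eps=1$. In (III), it follows from $|\nabla u|\le1+C_a\eps$ and Lemma \ref{lem:sup}, applied in balls of radius $\mu^{1/3}$.

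The function $w$ is harmonic for $|y|>\beta$, and $\int_{|y|<2\beta}|\nabla u|^2\lesssim\beta$ by Caccioppoli's inequality. Hence
\begin{equation}\label{eq:quad}
\int(w^2+y^2|\nabla w|^2)\lesssim\beta\|w\|_{L^1}+\beta^3\lesssim\eps^2\mu^{4/3}.
\end{equation}

On the axis of the chart, the weight satisfies
\begin{equation}\label{eq:nu}
1-1/q=\eps\,(\nu+o(1)),\qquad (\log q)_x\le\eps\,(\nu'+o(1)).
\end{equation}
In (I) and (II), $\nu=1-\alpha^2$; note that in (I) we have $(\log q)_x\to2(1/N-1)/x\le0$. In (III), $\nu=2g_y(x,0+)=c_0x^{N-1}$ with $c_0\ne0$. Indeed, relative to the coordinates of Lemma \ref{lem:lin}, the chart has derivative $1+\eps Gv+o(\eps)$, and its axis is displaced by $O(\eps)$.

\step2 We estimate the error terms in Lemma \ref{lem:id}. If a bounded set $F$ lies within distance $\beta$ of finitely many Lipschitz graphs, then
\[
\int_{B_4}|\cC\chi_F|^2\le C\iint_{F\times F}\log\frac{C}{|z-z'|}\le C\beta|F| .
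\]
The parts of $F_k$ outside the region under consideration contribute $\lesssim\eps\mu$ pointwise to $\cF=\Lambda\cC\chi_{F_k}$. Thus $\int|\cF|^2\lesssim\Lambda\eps^2\mu^{4/3}$. Since $q$ is comparable to $\Lambda$, \eqref{eq:J} gives
\[
\int_\Omega|\Psi|^2\lesssim\Lambda\eps^2\mu .
\]
Also, $|uG-y|\le L\sqrt q\,|w|+|y||\nabla w|$, and $\int_Eq|y|\lesssim\eps^2\mu^{4/3}$.

We now subtract \eqref{eq:V} from \eqref{eq:J}, with $\phi/q$ in place of $\phi$. By \eqref{eq:algebra2}, \eqref{eq:quad} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:area}
2\int\frac{1+|\nabla u|^2}q\,u_x^2\,\phi=\int_E(1-1/q)\,q\,\phi+\cR .
\end{equation}
In the same way, \eqref{eq:T} gives
\begin{equation}\label{eq:tension}
-4\int u_x^2\,\phi_x=\int_E(\log q)_x\,q\,\phi+\cR .
\end{equation}
These hold for test functions that are smooth at scale $c_a2^{-k}$ and independent of $y$ for $|y|\le c_a2^{-k}$.

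\step3 Let $\chi(y)$ be a cutoff at this scale. Let $\tau(x)$ and $b(x)$ be the mollifications, at the same scale, of
\[
\int u_x^2\,\chi\,dy\qquad\text{and}\qquad\int q\,\chi_E\,dy .
\]
Take $c_a$ small. By \eqref{eq:nu}, \eqref{eq:area} and \eqref{eq:tension},
\[
4\tau'\le\eps(\nu'+\eta)b+\cR,\qquad \eps(\nu-\eta)b\le K\tau+\cR,
\]
where $\eta>0$ is as small as we like. Here $K=C(L)$ in (I) and (II), while $K=4+\eta$ in (III).

If $\nu<0$, which can happen only in (III), then \eqref{eq:area} directly gives $\tau+\eps b\le\cR$. If $\nu>0$, we obtain
\[
\tau'\le(\nu'/\nu+1)\,\tau+\cR .
\]
The sharp value of $K$ is needed here when $\nu$ is not constant. In either case, Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
\tau(x)+\eps b(x)\le C\,\frac{\tau(x_0)}{|\nu(x_0)|}+\cR\qquad\text{for }x\ge x_0 .
\end{equation}

By \eqref{eq:peak} and \eqref{eq:change},
\begin{equation}\label{eq:inner}
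\Lambda|F(a)|\le C\sqrt a\,\eps\,\mathsf m_j,\qquad \int_{D_k\cap B_a}\cT_{F_k}\le Ca^{2N-1/2}\eps^2\mathsf m_j+\cR .
\end{equation}
In the chart, the annulus $\{a/4<|z|<a/2\}$ meets the axis in an interval. Its length is comparable to $a^N$ in (I), and to $a$ otherwise. So in every case the length times $|\nu|$ is comparable to $a^N$. Hence this interval contains a point $x_0$ with
\[
\tau(x_0)/|\nu(x_0)|\le C\sqrt a\,\eps^2\mathsf m_j+\cR .
\]

We integrate \eqref{eq:gronwall} along each ray and add \eqref{eq:inner}. Outside the strips where $\chi=1$ there are no zeros, so $\cT_{F_k}\lesssim(\eps\mu)^2$ there. Finally, we pass from $\cT_{F_k}$ to $\cT_{F_{k+1}}$ by \eqref{eq:change}. This proves \eqref{eq:claim}.
\end{proof}

\section{Open rays}\label{sec:open}

\begin{proposition}\label{prop:open}
Let $0$ have slope one and finite order, and suppose that the positive half-axis is open. Then near $0$
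\[
E\cap\{x>0\}=\{\gamma^-(x)\le y\le\gamma^+(x)\},
\]
where $\gamma^-<\gamma^+$ are $C^1$ and $(\gamma^\pm)'\to0$ as $x\to0$. Moreover, $G\to\pm1$ as $z\to0$ in the regions above and below these graphs.
\end{proposition}

\begin{proof}
It is enough to prove the corresponding statement over $[\frac12,1]$, for an arbitrary sequence as in Lemma \ref{lem:lin} and $j$ large. We drop the index $j$. Now $g$ is harmonic across the positive half-axis, and $g,g_x>0$ there. Since $\eps\ge r_j^N$, \eqref{eq:smalltheta} gives
\begin{equation}\label{eq:qopen}
|q-1|+|q_x|\le\eps^{c}|y| .
\end{equation}
Here and below, $c>0$ denotes small exponents.

\step1 Let $t=K\eps$, with $K$ so large that $|w|\le t/10$ in $B_4$. Define
\[
\nu^\pm(x)=\eps^{-1}\bigl(1-|u_y(x,\pm t)|\bigr),\qquad n_k=\int_{I_k}(|\nu^+|+|\nu^-|),
\]
where $I_k=[\frac12-2^{-k-2},1+2^{-k-2}]$. Let $I_{k+1}\subset I_k''\subset I_k'\subset I_k$ be equally spaced intervals.

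By Lemma \ref{lem:grad}, the function $f=\eps^{-1}(|\nabla u|^2-1-\eps^{1+c})_+$ is subharmonic. It is bounded, and
\begin{equation}\label{eq:negative}
(\nu^\pm)_-\le f(\cdot,\pm t)+\eps^c .
\end{equation}
Its $L^1$ limit is continuous and vanishes on the positive half-axis, so $f(\cdot,\pm t)\to0$ uniformly on $I_0$. Also, $\nu^\pm\to0$ in distributions, by Green's formula. Hence $n_0\to0$.

For $\pm y>t$, write
\begin{equation}\label{eq:repr}
-\frac w\eps=g_k^\pm+\frac1\pi\int_{I_k}\log|z\mp it-x'|\,\nu^\pm(x')\,dx' .
\end{equation}
The function $g^\pm_k$ has zero Neumann data over $I_k$, so it extends harmonically by reflection. Under the hypothesis of Remark \ref{rem:iter} for the numbers $n_k$, we have $g_k^\pm=g+o(1)$ in $C^1$ over $I_k'$.

\step2 Fix a small $\eta>0$. Call $x\in I_k''$ \emph{good} if the maximal function of $(|\nu^+|+|\nu^-|)\chi_{I_k}$ is at most $\eta$ at $x$. The other points have measure at most $Cn_k$.

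Let $x$ be good, and let $|x'-x|\le\eps^{3/4}$. At the points $(x',y)$ with $2t\le|y|\le1$, the potential in \eqref{eq:repr} is $O(\eta)$ and its gradient is $O(\eps^{-1/4})$. Consider the rescalings $u(x'+\eps\,\cdot)/\eps$ with $|x'-x|\le\frac12\eps^{3/4}$. As $\eta\to0$ and $j\to\infty$, any limit equals $|y|-b$ for $|y|>2K$, where $b=\lim g(x')>0$. By analytic continuation and the maximum principle, the limit is $(|y|-b)_+$.

Thus, for a fixed small $\eta$ and $j$ large, Proposition \ref{prop:known} applies. Over $|x'-x|\le\frac12\eps^{3/4}$, the set $E$ lies between two graphs, it contains the axis, and $|G\mp1|\le\frac12$ on its two sides.

Consider the thin strip between the upper graph and $\{y=4t\}$. The bounded harmonic function $\log|G|$ is $O(\eps^{3/4})$ on its top, and also on its bottom, where it equals $\frac12\log q$. Hence it is $O(\eps^{3/4})$ in the middle part of the strip. At distance $d$ from the graph, we get $|\nabla\log G|\le C\eps^{3/4}/d$. We integrate this downwards from $y=2t$, and argue in the same way below the axis. The result is
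\begin{equation}\label{eq:layer}
\int_{-t}^t\chi_\Omega\,|\nabla w|^2(x,y)\,dy\le C\eps^{5/2}\qquad\text{for good }x .
\end{equation}

\step3 Choose a Lipschitz function $0\le\phi(x)\le1$ that equals $1$ on $I_{k+1}$ and is supported in $I_k''$. We can arrange that $|\phi'|\le C2^k$, and that $\phi'=0$ outside the good set. Let $X=\phi(x)\chi(y)e_1$, where $\chi$ is a fixed cutoff, and insert $u=|y|+w$ in \eqref{eq:weight}. The terms linear in $w$ integrate to $-4\int w(x,0)\phi'\,dx=0$. By \eqref{eq:qopen}, we are left with
\[
\int_\Omega S(w):DX=\int_E\bigl((q-1)\phi\bigr)_x=O(2^k\eps^{2+c}).
\]
The part with $|y|<t$ is bounded by \eqref{eq:layer}. In the rest $w$ is harmonic, and we integrate by parts. This gives the balance of forces
\[
\sum_\pm\int\phi\,\nu^\pm\,\frac{w_x(x,\pm t)}\eps\,dx=O(2^k\eps^c).
\]
After symmetrization, the potential in \eqref{eq:repr} contributes at most $C\|\phi'\|_\infty n_k^2$. Therefore
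\begin{equation}\label{eq:force}
\sum_\pm\int\phi\,\nu^\pm\,\partial_xg_k^\pm\,dx\le C2^k(n_k^2+\eps^c),
\end{equation}
where $\partial_xg_k^\pm$ is bounded above and below by positive constants.

It remains to control the negative parts of $\nu^\pm$. The function $f$ vanishes at the good points of the axis. These fill at least half of every subinterval of $I_k''$ of length at least $Cn_k$. The usual harmonic measure estimate, applied at each such scale, gives $f(x,0)\le C(2^kn_k)^c$ on $I_k''$. Hence $\int_{I_k''}f(x,0)\,dx\le C^{k+1}n_k^{1+c}$. Comparing $f$ with its Poisson integral, we obtain
\[
\int\phi\,f(x,\pm t)\,dx\le C^{k+1}(n_k^{1+c}+\eps^c).
\]
Together with \eqref{eq:negative} and \eqref{eq:force}, this yields
\[
n_{k+1}\le C^{k+1}(n_k^{1+c}+\eps^c).
\]

By Remark \ref{rem:iter}, $n_k\le\eps^{c/2}$ for some $k$. For the first such $k$, the potential in \eqref{eq:repr} is $O(\eps^{c/2}|\log\eps|)$ whenever $2t\le|y|\le1$. The compactness argument of Step 2 now applies at every $x'\in[\frac12,1]$, and the proof is complete.
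\end{proof}

\section{Points of infinite order}\label{sec:infinite}

\begin{proposition}\label{prop:infinite}
A point of slope one that satisfies \eqref{eq:positive} has finite order.
\end{proposition}

\begin{proof}
Suppose that $0$ has infinite order. Then $|E\cap B_r|=O(r^p)$ for every $p$. We normalize the chart $H_F$ of a set $F$ by $H_F(0)=0$, and write $Z_F=H_F^{-1}$. Let $c_k(F)$ be the real part of the $k$-th Taylor coefficient of $\log Z_F'$ at $0$.

Let $E\cap B_{r/2}\subset F\subset E\cap B_{2r}$. By interior estimates, $\Phi$ is close in $L^2(B_{r/2})$ to $((Z_{\theta_r}^{-1})')^2$, up to any given power of $r$, provided $d$ is large. The same holds for $\Phi_F$. Since $\log Z_\theta'=i\theta$ has imaginary coefficients, we conclude that, for every $k$,
\begin{equation}\label{eq:ck}
c_k(F)\to0\quad\text{as }r\to0 .
\end{equation}
By \eqref{eq:theta}, the maps $Z_F$ are also bounded in $C^3(B_{r/4})$. After a rotation, $Z_F'(0)\to1$.

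\step1 We remove $E$ in thin conformal annuli. Fix a small exponent $\kappa>0$, and then a small radius $\rho_0$. Let $F_0=E\cap B_{4\rho_0}$ and $\sigma_0=|F_0|^\kappa$. With $Z_j=Z_{F_j}$, define inductively
\[
F_{j+1}=E\cap Z_j(B_{(1-\sigma_j)\rho_j}),\qquad \rho_{j+1}=(1-2\sigma_j)\rho_j,\qquad \sigma_{j+1}=\max(|F_{j+1}|^\kappa,\sigma_j/2).
\]
We have $|F_j|\le(\sigma_j\rho_j)^{1/(2\kappa)}$. So any fixed negative power of $\sigma_j\rho_j$ is absorbed by a small power of $|F_j|$, or of $|F_{j-1}|$.

Let $E_j=F_j\setminus F_{j+1}$. Since $\Phi_{F_{j+1}}-\Phi_{F_j}=\cS\chi_{E_j}$, Cauchy estimates show that $Z_{j+1}$ is defined on $B_{\rho_{j+1}}$, and that
\[
\|Z_{j+1}-Z_j\|_{C^3(B_{\rho_{j+1}})}\le(\sigma_j\rho_j)^2 .
\]
These errors are summable. Hence the maps $Z_j$ are uniformly bounded in $C^3$, the sets $F_j$ are nested, and $\sigma_j$ is non-increasing. By \eqref{eq:positive}, $\rho_j\to0$, for otherwise $\sigma_j$ would be bounded below.

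\step2 Let $j\ge1$, and let $k\le1/\sigma_j$ be even. We claim that
\begin{equation}\label{eq:moment}
c_k(F_{j+1})-c_k(F_j)\ge\rho_j^{-k}|E_j| .
\end{equation}
We linearize at $Z=Z_{j-1}$. To first order, a variation $\dot\Phi$ of $\Phi_F$ changes $\log Z'$ by
\[
-\frac12\Bigl(\psi+\frac{Z''}{Z'}\int_0^\zeta\psi\Bigr),\qquad \psi=Z'^2\,\dot\Phi\circ Z .
\]
Therefore, in $B_{\rho_{j+1}}$,
\[
\log Z_{j+1}'-\log Z_j'=\frac1{2\pi}\int_{E_j}K\bigl(\zeta,Z^{-1}(z)\bigr)\,dx\,dy+O\bigl(|F_{j-1}|^{1/2}|E_j|\bigr),
\]
where
\[
K(\zeta,t)=\psi_t+\frac{Z''}{Z'}\int_0^\zeta\psi_t,\qquad \psi_t(\zeta)=\frac{Z'(\zeta)^2}{(Z(\zeta)-Z(t))^2}.
\]
By Taylor's formula, for $|\zeta|<|t|$ we have
\[
K(\zeta,t)=\frac1{(\zeta-t)^2}+\frac{a_t}{\zeta-t}+O\bigl(|t|^{-1}+|\log|1-\zeta/t||\bigr),\qquad |a_t|\le C .
\]
So the $k$-th coefficient of $K(\cdot,t)$ is $(k+1)t^{-k-2}+O(|t|^{-k-1})$, uniformly in $k$.

For $t\in Z^{-1}(E_j)$ we have $\rho_{j+1}<|t|<(1+C\sigma_j)\rho_j$. We apply Lemma \ref{lem:height} in the chart of $F_{j-1}$. Here $m\le C|F_{j-1}|$, because $\cS$ is an isometry. Since $u$ vanishes at $0$ and at $t$, we get $|\Im t|\le\sigma_j^2\rho_j$. As $k$ is even and $k\sigma_j\le1$, it follows that $\Re t^{-k-2}\ge c\rho_j^{-k-2}$. This dominates both error terms, and \eqref{eq:moment} follows.

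\step3 Fix $i\ge1$, and let $k$ be the largest even integer with $k\le1/\sigma_i$. Summing \eqref{eq:moment} and using \eqref{eq:ck}, we obtain
\[
\sum_{j\ge i}\rho_j^{-k}|E_j|\le-c_k(F_i)\le\rho_i^{-k}.
\]
Hence $|F_j|\le(\rho_j/\rho_i)^k$ for all $j\ge i$.

Let $j$ be the first index with $\rho_j\le e^{-\sqrt{\sigma_i}}\rho_i$. Then $|F_j|\le\exp(-\frac12\sigma_i^{-1/2})$, and so
\[
\sigma_{j+1}\le\sigma_i/2,\qquad \rho_{j+1}\ge e^{-2\sqrt{\sigma_i}}\rho_i .
\]
We repeat the argument with $j+1$ in place of $i$, and so on. Since $\sum_l\sqrt{2^{-l}\sigma_i}<\infty$, the radii $\rho_j$ are bounded away from zero. This contradicts Step 1.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step1 Let $U\subset\Omega$ be the region above a $C^1$ graph through $0$. Suppose that $u=0$ on the graph, that $|G|=1$ on it away from $0$, and that $G\to1$ as $z\to0$ in $U$. Then $H=\int_0G\,dz$ has imaginary part $u$, and near $0$ it maps $U$ conformally onto the upper half-plane. For $Z=H^{-1}$, the function $-i\log Z'$ is bounded, and it is real on the real axis. By reflection it extends to a holomorphic function $\theta$, and $Z=Z_\theta$. By Proposition \ref{prop:known}, this proves (a) when $0$ is not singular.

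\step2 Suppose that $|E\cap B_r|=0$ for some $r$. By \eqref{eq:hopf}, $\Phi$ is holomorphic near $0$. If it vanishes to order $k-2$, then $\Phi\,dz^2=(d\varphi^{k/2})^2$ for a conformal map $\varphi$ with $\varphi(0)=0$. In each of the $k$ sectors where $h=|\Im\varphi^{k/2}|$ is positive, $u$ is a convex function of $h$ with derivative $\pm1$. Since $u\ge0$ and $u(0)=0$, we get $u=h$. This is (d).

\step3 It remains to consider a singular point that satisfies \eqref{eq:positive}. By Lemma \ref{lem:grad} and Proposition \ref{prop:closed}, its slope is one. By Proposition \ref{prop:infinite}, it has finite order. By Propositions \ref{prop:finite} and \ref{prop:closed}, $N>1$ and at least one half of the axis is open.

If both halves are open, Proposition \ref{prop:open} shows that $\Omega$ consists of two regions as in Step 1, whose boundaries meet only at $0$. This is (b).

Suppose finally that the positive half is open and the negative half is closed. Let $\mathcal K$ be the closed cusp given by Proposition \ref{prop:open}. By Proposition \ref{prop:closed}, $\Phi$ is holomorphic outside $\mathcal K$. It tends to $1$ at the origin, by Proposition \ref{prop:open} and interior estimates. Let $H=\int_0\sqrt\Phi\,dz$. As in Step 2, $u=|\Im H|$. Since $H'\to1$, the map $H$ sends the complement of $\mathcal K$ conformally onto a neighborhood of $0$ slit along the positive axis. The function $-i\log Z'$ is bounded, and it is real on both sides of the slit. Reflection in the variable $\sqrt\zeta$ gives (c).
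\end{proof}

\section{Applications of Theorem \ref{thm:main}}\label{sec:appl}

\subsection{Weak solutions}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
The function $u$ is harmonic in $\Omega$. By \eqref{eq:density}, it is locally Lipschitz, and its blow-up at each point of $\red\Omega$ is $(z\cdot\nu)_+$, where $\nu$ is the inner normal; see \cite[Section 4]{AC81} or \cite[Lemma 2.1]{FZ24}.

Let $\varrho_\delta$ be a radial mollifier, and let $u_\delta=\varrho_\delta*u$. For a smooth field $X$ with compact support,
\[
\int S(u_\delta):DX=2\int X\cdot\nabla u_\delta\,\Delta u_\delta=2\int_{\red\Omega}\varrho_\delta*(X\cdot\nabla u_\delta)\,d\cH^1 .
\]
The last integrand is bounded, and it converges pointwise to $\frac12X\cdot\nu$. Hence
\[
\int S(u):DX=\int_{\red\Omega}X\cdot\nu\,d\cH^1=-\int_\Omega\Div X,
\]
and $u$ is stationary. In cases (c) and (d) of Theorem \ref{thm:main}, the measure $\Delta u$ charges an arc that has $\Omega$ on both sides. Such an arc does not meet $\red\Omega$, so only (a) and (b) are possible.
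\end{proof}

\subsection{Poisson kernel regularity}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Let $u$ be the Green function of $\Omega$, extended by zero. Near a point of $\partial\Omega\cap B$, it is continuous and satisfies $\Delta u=Q\,\cH^1|_{\red\Omega}$. Since $\log Q$ is harmonic, locally $Q=|\varphi'|$ for a conformal map $\varphi$. Then $u\circ\varphi^{-1}$ satisfies the hypotheses of Theorem \ref{thm:weak}.
\end{proof}

\begin{thebibliography}{AIM09}

\bibitem[AFS26]{AFS26} F. Abedin, W. M. Feldman and K. Stinson, \emph{Variational properties of Perron's extremal solutions in the Bernoulli one-phase problem}, arXiv:2609.14981.

\bibitem[AC81]{AC81} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem[AIM09]{AIM09} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

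\bibitem[BSS76]{BSS76} G. R. Baker, P. G. Saffman and J. S. Sheffield, \emph{Structure of a linear array of hollow vortices of finite cross-section}, J. Fluid Mech. 74 (1976), 469--476.

\bibitem[BR93]{BR93} M. S. Baouendi and L. P. Rothschild, \emph{A local Hopf lemma and unique continuation for harmonic functions}, Internat. Math. Res. Notices (1993), 245--251.

\bibitem[DSV]{DSV} G. De Philippis, L. Spolaor and B. Velichkov, \emph{(Quasi-)conformal methods in two-dimensional free boundary problems}, J. Eur. Math. Soc.

\bibitem[DeS11]{DeS11} D. De Silva, \emph{Free boundary regularity for a problem with right hand side}, Interfaces Free Bound. 13 (2011), 223--238.

\bibitem[Del91]{Del91} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991), 553--586.

\bibitem[DR26]{DR26} J. Domingo-Pasarin and X. Ros-Oton, \emph{Regularity of Lipschitz free boundaries for weak solutions of Alt-Caffarelli type problems}, arXiv:2601.20493.

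\bibitem[EM94]{EM94} L. C. Evans and S. M\"uller, \emph{Hardy spaces and the two-dimensional Euler equations with nonnegative vorticity}, J. Amer. Math. Soc. 7 (1994), 199--219.

\bibitem[FSV26]{FSV26} L. Ferreri, L. Spolaor and B. Velichkov, \emph{Fine structure of the two-phase Bernoulli free boundaries in 2D}, arXiv:2604.23843.

\bibitem[FZ24]{FZ24} A. Figalli and Y. R.-Y. Zhang, \emph{Serrin's overdetermined problem in rough domains}, arXiv:2407.02293.

\bibitem[GL86]{GL86} R. Gulliver and H. B. Lawson, \emph{The structure of stable minimal hypersurfaces near a singularity}, Proc. Sympos. Pure Math. 44 (1986), 213--237.

\bibitem[JK16]{JK16} D. Jerison and N. Kamburov, \emph{Structure of one-phase free boundaries in the plane}, Int. Math. Res. Not. (2016), 5922--5987.

\bibitem[KL37]{KL37} M. Keldysh and M. Lavrentiev, \emph{Sur la repr\'esentation conforme des domaines limit\'es par des courbes rectifiables}, Ann. Sci. \'Ecole Norm. Sup. 54 (1937), 1--38.

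\bibitem[KW25]{KW25} D. Kriventsov and G. S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, Comm. Pure Appl. Math. 78 (2025); arXiv:2306.10131.

\bibitem[LV91]{LV91} J. L. Lewis and A. Vogel, \emph{On pseudospheres}, Rev. Mat. Iberoamericana 7 (1991), 25--54.

\bibitem[Sak91]{Sak91} M. Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991), 263--297.

\bibitem[Sim85]{Sim85} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. 1161, Springer, 1985, 206--277.

\bibitem[Tra02]{Tra02} M. Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. 60 (2002), 103--153.

\bibitem[Tra14]{Tra14} M. Traizet, \emph{Classification of the solutions to an overdetermined elliptic problem in the plane}, Geom. Funct. Anal. 24 (2014), 690--720.

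\bibitem[VW11]{VW11} E. V\u{a}rv\u{a}ruc\u{a} and G. S. Weiss, \emph{A geometric approach to generalized Stokes conjectures}, Acta Math. 206 (2011), 363--403.

\bibitem[Wei98]{Wei98} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998), 439--455.

\bibitem[Wei03]{Wei03} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003), 311--340.

\bibitem[Zha26]{Zha26} Y. R.-Y. Zhang, \emph{Serrin's overdetermined theorem and weak Bernoulli laws without Alt--Caffarelli regularity}, arXiv:2605.02034.

\end{thebibliography}
\end{document}
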